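\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{typearea}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1: #2}}

\begin{document}

\title{Non-uniqueness for uniformly elliptic Hamilton--Jacobi--Bellman--Isaacs equations\\ with H\"older continuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
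\maketitle

\begin{abstract}
\noindent
Stochastic differential games and risk minimization problems are commonly studied by identifying their value with the unique viscosity solution of a Hamilton--Jacobi--Bellman--Isaacs equation. With non-degenerate noise and a single controller, continuous coefficients are enough for uniqueness. With two players the Hamiltonian is not convex, and the available theorems, which go back to Ishii and Lions, require a H\"older exponent of about $1/2$.

We show that this requirement cannot be removed. For every $\gamma<1/2$ we construct a uniformly elliptic equation $F(D^2U,x)=0$, with $\gamma$-H\"older coefficients, that has two viscosity solutions vanishing on the boundary of a ball. The corresponding parabolic problem also has two solutions. The proof rests on an elementary construction of singular solutions to equations with constant coefficients. Their singular sets have Hausdorff dimension arbitrarily close to that of the ambient space.
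\end{abstract}

\section{Introduction and main results}

Fix a horizon $T>0$ and a dimension $d$. Write $\Sym$ for the space of symmetric $d\times d$ matrices and $\|\cdot\|$ for the operator norm. We consider Hamiltonians $F:\Sym\times\R^d\to\R$ that are uniformly elliptic: for some $\lambda\in(0,1]$,
\begin{equation}\label{Al}\tag{A$\lambda$}
\lambda\Tr M'\le F(M+M',x)-F(M,x)\le\lambda^{-1}\Tr M'\qquad\text{whenever }M'\ge0 .
\end{equation}
We say that $F$ has $\gamma$-H\"older coefficients if, for some constant $C$,
\begin{equation}\label{Ag}\tag{A$\gamma$}
|F(M,x)-F(M,y)|\le C\,|x-y|^\gamma\,(1+\|M\|).
\end{equation}
Our subject is the uniqueness of viscosity solutions to the terminal value problem
\begin{equation}\label{P}\tag{P}
-\partial_tV-F(D^2V,x)=0\ \text{ in }(0,T)\times\R^d,\qquad V(T,\cdot)=0,
\end{equation}
and to the Dirichlet problem in the Euclidean unit ball $B_1$,
\begin{equation}\label{D}\tag{D}
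F(D^2U,x)=0\ \text{ in }B_1,\qquad U=0\ \text{ on }\partial B_1 .
\end{equation}

\begin{example}\label{ex:hjbi}
Suppose that an agent chooses an action $a$, and that an adversary then distorts the volatility through a parameter $\beta$, at the price of a penalty $\pi$. This is the dual picture of minimizing a convex risk measure. Dynamic programming formally leads to the Hamilton--Jacobi--Bellman--Isaacs (HJBI) equation \eqref{P} with
\begin{equation}\label{H}\tag{H}
F(M,x)=\inf_{a\in\mathbb A}\,\sup_{\beta\in\mathbb B}\Big\{\tfrac12\Tr\big(\sigma\sigma^\top(x,a,\beta)M\big)+f(x,a)-\pi(a,\beta)\Big\}.
\end{equation}
We say that $F$ is \emph{of the form} \eqref{H} if it is finite and given by this formula, where $\sigma$ and $f$ are bounded and $\gamma$-H\"older in $x$, uniformly in $(a,\beta)$, and $\sigma\sigma^\top$ is uniformly positive definite. The penalty does not depend on the state and need not be bounded. Such an $F$ satisfies \eqref{Al} and \eqref{Ag}.
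\end{example}

Uniqueness is what allows an equation to characterize a value function, and it underlies the convergence of numerical schemes \cite{BS}. For these reasons Backhoff-Veraguas, Reppen and Tangpi \cite{BRT} prove a comparison principle for the HJBI equation that they associate with the control of optimized certainty equivalents. As is customary for games \cite{FS}, they take the volatility to be Lipschitz in the state, even though it is non-degenerate.

With one player, non-degeneracy makes such regularity unnecessary. If $F$ is linear \cite{SV}, or convex or concave in $M$ \cite{Ca,CCKS}, any modulus of continuity can replace $|x-y|^\gamma$ in \eqref{Ag}. For general $F$, Ishii and Lions \cite{IL} proved uniqueness for the Dirichlet problem when $\gamma>1/2$. To our knowledge it has remained open whether this threshold belongs to the problem or only to the proof, and in particular whether continuous coefficients suffice. We show that it belongs to the problem.

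\subsection*{Main results}

\begin{theorem}\label{thm:main}
Let $q\ge5$ be an integer, let $d=3q^2$, and let
\begin{equation}\label{eq:range}
0<\gamma<\frac12-\frac1{2(q-3)} .
\end{equation}
There is a Hamiltonian $F$ of the form \eqref{H}, periodic in $x$ and satisfying \eqref{Al} and \eqref{Ag}, such that
\begin{itemize}
\item Problem \eqref{P} has two distinct bounded continuous viscosity solutions;
\item Problem \eqref{D} has two distinct viscosity solutions in $C(\overline B_1)$.
\end{itemize}
\end{theorem}

Thus uniqueness fails for every $\gamma<1/4$ in dimension $75$, and for every $\gamma<1/2$ in a sufficiently high dimension. The exponent $1/2$ of Ishii and Lions is optimal. If one only asks for \eqref{Al} and \eqref{Ag}, then $F$ can even be taken of class $C^\infty$ in $(M,x)$; see Remark~\ref{rem:smooth}.

The main ingredient is a new family of singular solutions to equations that do not depend on $x$.

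\begin{theorem}\label{thm:singular}
Let $d=75$ and $\varepsilon>0$. There are $F_0:\Sym\to\R$ satisfying \eqref{Al}, an open cube $Q$, a viscosity solution $v$ of $F_0(D^2v)=0$ in $Q$, and a compact Lebesgue null set $\Sigma\subset Q$ with the following properties. The function $v$ is smooth in $Q\setminus\Sigma$ and twice differentiable at no point of $\Sigma$. Moreover,
\[
\dim_H\Sigma>d-\varepsilon\qquad\text{and}\qquad \|D^2v\|^\varepsilon\notin L^1_{\rm loc}(Q).
\]
\end{theorem}

In particular, solutions of uniformly elliptic equations with constant coefficients need not belong to $W^{2,1}_{\rm loc}$.

\begin{remark}
The two theorems are linked as follows. Let $\rho$ be the distance to $\Sigma$. The Hessian of $v$ has size $\rho^{-\mu}$ for some $\mu\in(0,1)$, and no test function touches $v$ at a point of $\Sigma$. The set $\Sigma$ is so large that it can hide the maximum of a much less singular function $w$, whose Hessian has size $\rho^{-\nu}$ with $\nu$ close to $0$. We make $v+w$ a strict subsolution and $v$ a strict supersolution of the same equation. For this the equation has to absorb a relative error $\rho^{\mu-\nu}$ over distances $\rho^{1+\mu-\nu}$. That is compatible with \eqref{Ag} when $\gamma<(\mu-\nu)/(1+\mu-\nu)$, and this bound tends to $1/2$ as $\mu\to1$ and $\nu\to0$.
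\end{remark}

\begin{remark}
Some questions are left open. Our dimension is large and grows as $\gamma\uparrow1/2$, and we do not know whether this is necessary. The penalty $\pi$ in our example is unbounded, which \eqref{Al} and \eqref{Ag} allow. We do not settle the narrower class in which $\pi$ is bounded. Finally, Theorem~\ref{thm:main} concerns the general theory and makes no statement on the particular equation of \cite{BRT}, in which only one player acts on the second order terms.
\end{remark}

\subsection*{Relation with the literature}

The threshold of \cite{IL} has been lowered slightly by means of interior $C^{1,\chi}$ estimates; see Jensen and \'Swi\k{e}ch \cite{JS} and Krylov \cite{Kr}. The gain depends on the dimension and on the ellipticity constant. Theorem~\ref{thm:main} shows that no gain is uniform in these parameters. For merely continuous $F$, Crandall, Kocan, Lions and \'Swi\k{e}ch \cite{CKLS} constructed a minimal and a maximal solution. We use their approximation argument at the end of our proof, and our result shows that these two solutions can differ.

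The earlier counterexamples known to us give up either continuity or uniform ellipticity. Nadirashvili \cite{Na} and Safonov \cite{Sa} proved non-uniqueness for linear equations with measurable coefficients. Brustad \cite{Br} showed that comparison fails for the special Lagrangian equation with a continuous phase, which is not uniformly elliptic.

Non-classical solutions of $F_0(D^2v)=0$ were discovered by Nadirashvili and Vl\u{a}du\c{t} \cite{NV1,NV2}, and exist from dimension five on \cite{NTV}. These solutions are homogeneous and come from special cubic forms. They are singular at a point, or on a subspace after variables are added. We borrow from these works the principle that a function solves a uniformly elliptic equation once the differences of its Hessians are uniformly indefinite. Our way of meeting this condition is different. We superpose rescaled copies of one bump function, in the spirit of convex integration.

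In the other direction, Armstrong, Silvestre and Smart \cite{ASS} proved that for $F_0\in C^1$ the singular set has codimension at least some $\varepsilon(d,\lambda)>0$. See \cite{Chu,GH} for recent work on singular sets and partial regularity. Theorem~\ref{thm:singular} shows that, among all $F_0$ satisfying \eqref{Al}, there is no such bound independent of $\lambda$.

\subsection*{Outline}

Section~\ref{sec:singular} contains the construction of $v$ and the proof of Theorem~\ref{thm:singular}. In Section~\ref{sec:comparison} we disprove the comparison principle and deduce Theorem~\ref{thm:main}.

\section{Singular solutions}\label{sec:singular}

We first fix the notion of solution, for which \cite{CIL} is the standard reference.

\begin{definition}
A continuous function $u$ satisfies $F(D^2u,x)\ge r$ in the viscosity sense if $F(D^2\varphi(x),x)\ge r$ whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $x$. The inequality $F(D^2u,x)\le r$ is defined with local minima. For $r=0$ we speak of subsolutions and supersolutions, respectively, and a solution is both. The definitions for \eqref{P} are analogous.
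\end{definition}

From now on $|\cdot|$ is the maximum norm on $\R^d$, distances refer to this norm, and $Q_r=[-r,r]^d$. The largest eigenvalue of $M\in\Sym$ is $\lmax(M)$. Testing $M$ on the vectors $\mathbf e_j\pm\mathbf e_{j'}$ gives, for $j\ne j'$,
\begin{equation}\label{eq:witness}
\lmax(\pm M)\ \ge\ |M_{jj'}|-\max\big(|M_{jj}|,|M_{j'j'}|\big).
\end{equation}

Let $q\ge5$ and $d=3q^2$. Split $\{1,\dots,d\}$ into $q$ groups $I_h$ of size $3q$. The index $h$ is always read modulo $q$. By \emph{block $h$} of a matrix we mean its entries with both indices in $I_h$. For a pair $e=\{j,j'\}$ we write $\partial_e=\partial_j\partial_{j'}$. We start with a polynomial whose Hessian has zero diagonal and records the position in every block.

\begin{lemma}\label{lem:p}
There are a polynomial $p$ of degree three and, for every $h$ and every $i\in\{1,\dots,d\}$, a pair $e(h,i)$ of distinct elements of $I_h$ such that
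\[
\partial_{jj}p=0\ \text{ for all }j,\qquad \partial_{e(h,i)}\,p(y)=1+y_i .
\]
\end{lemma}

\begin{proof}
Split $I_h$ into $q$ triples. For $i\in I_h$, let $e(h,i)$ consist of the two other elements of the triple containing $i$. There remain $9q(q-1)/2\ge 3q(q-1)$ pairs in $I_h$, so we can assign distinct remaining pairs $e(h,i)$ to the indices $i\notin I_h$. Let $P$ be the sum of the distinct monomials $y_iy_jy_{j'}$ with $\{j,j'\}=e(h,i)$ for some $h$. A monomial coming from a group other than $I_h$ has at most one variable in $I_h$. Hence each pair $e(h,i)$ occurs in exactly one monomial, and $\partial_{e(h,i)}P=y_i$. Take $p(y)=P(y_1+1,\dots,y_d+1)$.
\end{proof}

Fix a smooth function $\phi$, compactly supported in the interior of $Q_{1/2}$, that equals $p$ near $Q_{1/4}$. Let $C_0\ge1$ bound $|\phi|$, all $|\partial_{jj'}\phi|$, and the Lipschitz constants of all $\partial_{jj'}\phi$. Put
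\[
\theta=\frac1{16},\qquad \delta=\frac1{3C_0},
\]
and let $N$ be a large integer. We define widths $r_k^h$ and amplitudes $\kappa_k$ by $r_0^h=\kappa_0=1$ and, for $k\ge1$,
\[
r_k^h=\begin{cases}\theta\, r_{k-1}^h&\text{if }h\equiv k\text{ or }h\equiv k-1,\\ \theta\, r_{k-1}^h/N&\text{otherwise,}\end{cases}
\qquad\qquad \kappa_k=\frac{\delta\theta^3}{N}\,\kappa_{k-1}.
\]
So at step $k$ the two groups $I_{k-1}$ and $I_k$ are \emph{kept}, and the others are subdivided. Write $r_{k,i}=r_k^h$ for $i\in I_h$, and let $R_k$ be the diagonal matrix with entries $r_{k,i}$. In block $h$, the Hessian of $\kappa_k\phi(R_k^{-1}\,\cdot)$ has entries bounded by $C_0s_k^h$, where
\begin{equation}\label{eq:s}
s_k^h:=\frac{\kappa_k}{(r_k^h)^2},\qquad
\frac{s_k^h}{s_{k-1}^h}=\begin{cases}\delta\theta/N&\text{if $I_h$ is kept at step $k$,}\\ \delta\theta N&\text{otherwise.}\end{cases}
\end{equation}
Define $L$, $\mu$ and $\nu_0$ by
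\[
L=N^{1-2/q}/\theta,\qquad \kappa_k=L^{-(2-\mu)k},\qquad\theta=L^{-\nu_0}.
\]
Then
\begin{equation}\label{eq:limits}
\mu\to\frac{q-4}{q-2}\quad\text{and}\quad\nu_0\to0\qquad\text{as }N\to\infty,
\end{equation}
and we take $N$ so large that $0<\mu<1$. Below, $c$ and $C$ are positive constants that may depend on $q$ and $N$, but not on $k$ or on the points considered. We write $A\asymp B$ for $cB\le A\le CB$. Since $r_{k+q}^h=L^{-q}r_k^h$, we have $r_k^h\asymp L^{-k}$ and $s_k^h\asymp L^{\mu k}$.

The next lemma says that block $k$ is dominated by step $k-1$.

\begin{lemma}\label{lem:peak}
If $N$ is large enough, then for all $k\ge1$
\begin{equation}\label{eq:peak}
C_0\Big(s_k^k+\sum_{l=0}^{k-2}s_l^k\Big)\le\frac1{100}\,s_{k-1}^k .
\end{equation}
\end{lemma}

\begin{proof}
The group $I_k$ is subdivided at the steps $k-1,\dots,k-q+2$ and kept at the steps $k-q+1$ and $k-q$. By \eqref{eq:s}, the ratio $s^k_{k-1-t}/s^k_{k-1}$ equals $(\delta\theta)^{-t}$ times $N^{-t}$ for $1\le t\le q-2$, times $N^{3-q}$ for $t=q-1$, and times $N^{4-q}$ for $t=q$. As $q\ge5$, these ratios are at most $\eta:=(\delta\theta)^{-q}/N$. The pattern has period $q$, so for $\eta<1$ the sum in \eqref{eq:peak} is at most $q\eta(1-\eta)^{-1}s^k_{k-1}$. Finally, $s_k^k=\delta\theta s_{k-1}^k/N$.
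\end{proof}

We assume \eqref{eq:peak} from now on. We shall define sets $Z_k\subset\R^d$ of \emph{centers of generation $k$}, and put
\[
v_k(x)=\sum_{l=0}^k\kappa_l\sum_{z\in Z_l}\phi\big(R_l^{-1}(x-z)\big).
\]
Start with $Z_0=\Z^d$. The construction will maintain the following property:
\begin{equation}\label{eq:nested}
\parbox{0.82\textwidth}{the cells $z+R_kQ_{1/2}$, $z\in Z_k$, have disjoint interiors, and for $k\ge1$ each of them lies in $z'+R_{k-1}Q_{1/9}$ for some $z'\in Z_{k-1}$, the parent of $z$.}
\end{equation}
Suppose that $Z_0,\dots,Z_{k-1}$ are given. Let $z\in Z_{k-1}$, and let $z^0,\dots,z^{k-1}=z$ be its chain of ancestors. On the box $z+R_{k-1}Q_{1/4}$ we have $v_{k-1}(x)=\sum_{l<k}\kappa_l\,p(R_l^{-1}(x-z^l))$. On this box, therefore, $\partial_{jj}v_{k-1}=0$ for all $j$, and
\begin{equation}\label{eq:reading}
\partial_{e(k,i)}v_{k-1}(x)=\sum_{l<k}s_l^k\Big(1+\frac{x_i-z_i^l}{r_{l,i}}\Big)=s_{k-1}^k+\ell_{k,i}\,(x_i-z_i^*).
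\end{equation}
Here the slope
\begin{equation}\label{eq:slope}
\ell_{k,i}:=\sum_{l<k}\frac{s_l^k}{r_{l,i}}\ \ge\ \frac{s_{k-1}^k}{r_{k-1,i}}
\end{equation}
does not depend on $z$, and the second equality in \eqref{eq:reading} defines the \emph{corrected center} $z^*$. Evaluating at $x=z$ and using \eqref{eq:peak}, we find $|z_i^*-z_i|\le r_{k-1,i}/100$. The children of $z$ are the points $z^*+R_k\xi$, where $\xi$ ranges over
\[
\Xi_k:=\{\xi\in\Z^d:\ |\xi|\le N,\ \ \xi_i=0\text{ for }i\in I_{k-1}\cup I_k\},
\]
and $Z_k$ is the set of all children. Property \eqref{eq:nested} holds because $\frac1{100}+\frac32\theta<\frac19$. The point of using $z^*$ rather than $z$ is that the position relative to the children can now be read from the Hessian, by a rule that is the same for all parents.

Set
\[
D_k=Z_k+R_kQ_{1/4},\qquad E_k=Z_k+R_kQ_{1/8},\qquad \Sigma=\bigcap_{k\ge0}E_k,\qquad v=\lim_{k\to\infty}v_k .
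\]
The limit is uniform, and all these objects are $\Z^d$-periodic. Let $\rho=\dist(\cdot,\Sigma)\le1/2$. The complement of $\Sigma$ is the union of $\Omega_0=\R^d\setminus E_0$ and of the sets $\Omega_k=E_{k-1}\setminus E_k$, $k\ge1$. Outside the closed set $E_k$ we have $v=v_k$.

\begin{lemma}\label{lem:size}
We have $\rho\asymp L^{-k}$ on $\Omega_k$. The function $v$ is smooth outside $\Sigma$, where
\[
\|D^2v\|\le C\rho^{-\mu}\qquad\text{and}\qquad\|D^3v\|\le C\rho^{-1-\mu}.
\]
On $E_0\setminus\Sigma$ we also have $\|D^2v\|\ge c\rho^{-\mu}$.
\end{lemma}

\begin{proof}
Each box of $E_{k-1}$ meets $\Sigma$, and $\Sigma\subset Z_k+R_kQ_{1/9}$. This gives the first claim. At any point, generation $l$ contributes at most one term to $v$, and its derivatives of order $j$ are bounded by $CL^{(j-2+\mu)l}$. Summing over $l\le k$ gives the upper bounds on $\Omega_k$. If $k\ge1$, then on $\Omega_k$ generation $k-1$ contributes at least $\frac78s_{k-1}^k$ to $\partial_{e(k,1)}v$. By \eqref{eq:peak}, the other generations contribute at most $s_{k-1}^k/100$ in absolute value.
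\end{proof}

The following proposition is the heart of the construction.

\begin{proposition}\label{prop:hyp}
For all $x,x'\in E_0\setminus\Sigma$, the matrix $\Delta=D^2v(x)-D^2v(x')$ satisfies
\begin{equation}\label{eq:hyp}
\lmax(\pm\Delta)\ge c\,\|\Delta\| .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: One generation.} Let $k\ge1$ and $x,x'\in D_{k-1}$. We show that $\Delta_k:=D^2v_k(x)-D^2v_k(x')$ satisfies \eqref{eq:hyp}.

Let $z\in Z_{k-1}$ be the center whose box contains $x$, and put $y=R_k^{-1}(x-z^*)$. Define $y'$ from $x'$ in the same way; the two centers may differ. On the box of $z$,
\[
v_k(x)=v_{k-1}(x)+\kappa_k\Phi(y),\qquad\text{where }\Phi:=\sum_{\xi\in\Xi_k}\phi(\cdot-\xi).
\]
The terms of $\Phi$ have disjoint supports, so its second derivatives are $C_0$-Lipschitz. Consider the rescaled matrix $\tilde\Delta=\kappa_k^{-1}R_k\Delta_kR_k$. Since $v_{k-1}$ contributes nothing to the diagonal,
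\begin{equation}\label{eq:diag}
|\tilde\Delta_{jj}|\le C_0|y-y'|\qquad\text{for all }j .
\end{equation}
Choose $i$ with $|y_i-y_i'|=|y-y'|$. By \eqref{eq:reading}, the contribution of $v_{k-1}$ to the entry $e(k,i)$ of $\tilde\Delta$ is $\ell_{k,i}r_{k,i}(y_i-y_i')/s_k^k$. By \eqref{eq:slope} and \eqref{eq:s},
\[
\frac{\ell_{k,i}\,r_{k,i}}{s_k^k}\ \ge\ \frac{s_{k-1}^k}{s_k^k}\cdot\frac{r_{k,i}}{r_{k-1,i}}\ \ge\ \frac N{\delta\theta}\cdot\frac\theta N\ =\ 3C_0 .
\]
Taking $\Phi$ into account, we obtain
\begin{equation}\label{eq:offdiag}
|\tilde\Delta_{e(k,i)}|\ge2C_0|y-y'| .
\end{equation}
So the largest off-diagonal entry of $\tilde\Delta$ is, in absolute value, at least twice every diagonal entry. Applying \eqref{eq:witness} to that entry gives $\lmax(\pm\tilde\Delta)\ge\|\tilde\Delta\|/(2d)$. As $\|R_k\|\|R_k^{-1}\|\le C$, the claim follows. In particular, \eqref{eq:hyp} holds when $x$ and $x'$ lie in the same set $\Omega_k$.

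\step{2}{Consecutive generations.} Let $x\in\Omega_k$ and $x'\in\Omega_{k+1}$, with $k\ge1$. Near both points we have $v=v_{k+1}$. If $x\in D_k$, we apply Step~1 with $k+1$ in place of $k$.

Suppose that $x\notin D_k$. Both points lie in $D_{k-1}$, and in the notation of Step~1 we have $\dist(y,\Xi_k)>1/4$ and $\dist(y',\Xi_k)\le1/8$. Hence $|y-y'|\ge1/8$. By \eqref{eq:diag} and \eqref{eq:offdiag}, the right side of \eqref{eq:witness} for the matrix $\Delta_k$ and the pair $e(k,i)$ is at least $C_0s_k^k/8$. The group $I_k$ is still kept at step $k+1$. Therefore the entries of $\Delta-\Delta_k$ in block $k$ are bounded by $C_0s_{k+1}^k=C_0s_k^k\,\delta\theta/N\le C_0s_k^k/32$. It follows that $\lmax(\pm\Delta)\ge C_0s_k^k/16\ge cL^{\mu k}$. On the other hand, $\|\Delta\|\le CL^{\mu k}$ by Lemma~\ref{lem:size}.

\step{3}{Distant generations.} Let $x\in\Omega_l$ and $x'\in\Omega_k$, with $l\le k-2$. Generation $k-1$ contributes nothing to $D^2v(x)$. Its contribution to $D^2v(x')$ has zero diagonal, and its entry $e(k,1)$ is at least $\frac78s_{k-1}^k$. By \eqref{eq:peak}, all other generations together change each entry of $\Delta$ in block $k$ by at most $s_{k-1}^k/50$. So \eqref{eq:witness} gives $\lmax(\pm\Delta)\ge s_{k-1}^k/2\ge cL^{\mu k}$, and again $\|\Delta\|\le CL^{\mu k}$.
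\end{proof}

Next we show that $v$ cannot be touched on $\Sigma$. Write $\mathsf D_\zeta v(x)=v(x+\zeta)+v(x-\zeta)-2v(x)$.

\begin{lemma}\label{lem:notouch}
There are nonzero vectors $\zeta_k^\pm\to0$ such that, for all $x\in\Sigma$,
\[
\pm\mathsf D_{\zeta_k^\pm}v(x)\ge c\,|\zeta_k^\pm|^{2-\mu}.
\]
\end{lemma}

\begin{proof}
Let $\{j,j'\}=e(k,1)$, $t=r_{k-1}^k/8$ and $\zeta_k^\pm=t(\mathbf e_j\pm\mathbf e_{j'})$. Since $x\in E_{k-1}$, the three points entering the second difference lie in one box of $D_{k-1}$. There $v_{k-1}$ is a cubic polynomial whose Hessian has zero diagonal. By \eqref{eq:reading} and \eqref{eq:peak},
\[
\pm\mathsf D_{\zeta_k^\pm}v_{k-1}(x)=2t^2\,\partial_{jj'}v_{k-1}(x)\ge t^2s_{k-1}^k=\kappa_{k-1}/64 .
\]
Second differences of $v-v_{k-1}$ are bounded by $4C_0\sum_{l\ge k}\kappa_l\le8C_0\kappa_k\le\kappa_{k-1}/128$. It remains to note that $\kappa_{k-1}\asymp t^{2-\mu}$.
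\end{proof}

We also need the geometry of $\Sigma$. By \eqref{eq:reading}, the coordinate $z_i^*$ depends only on the $i$-th coordinates of $z$ and its ancestors. By induction, $Z_k$ is therefore a product of subsets of $\R$. Consequently
\[
E_k\cap Q_{1/2}=\prod_{i=1}^dE_{k,i},\qquad \Sigma\cap Q_{1/2}=\prod_{i=1}^d\Sigma_i,\qquad\Sigma_i=\bigcap_kE_{k,i}.
\]
Each $E_{k,i}$ is a union of disjoint intervals of length $r_{k,i}/4$, which we call the intervals of generation $k$. Put $E_{-1,i}=[-\frac12,\frac12]$, and let $|E_{k,i}|$ denote the Lebesgue measure. Let $m_i$ be the probability measure on $\Sigma_i$ that gives equal mass to all intervals of the same generation.

\begin{lemma}\label{lem:measure}
For $k\ge1$ we have $\theta\le|E_{k,i}|/|E_{k-1,i}|\le3\theta$. If $-1\le k\le l$, $l\ge0$, and $J$ is an interval of length at most $L^{-l}$, then
\begin{equation}\label{eq:frostman}
|E_{k,i}|\;m_i(J)\le CL^{-l+\nu_0(l-k)} .
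\end{equation}
\end{lemma}

\begin{proof}
The ratio is $\theta$ if the group of $i$ is kept at step $k$, and $\theta(2N+1)/N$ otherwise. The interval $J$ meets at most $C$ intervals of generation $l$. Each of them has mass at most $CL^{-l}/|E_{l,i}|$, and $|E_{l,i}|\ge\theta^{l-k}|E_{k,i}|$.
\end{proof}

For $\Lambda\ge1$ we use the Pucci operator
\begin{equation}\label{eq:pucci}
\Pu(M):=\sup_{I\le B\le\Lambda I}\Tr(BM)\ \ge\ \Lambda\,\lmax(M)-d\,\|M\| .
\end{equation}
It is Lipschitz continuous. By Proposition~\ref{prop:hyp}, for all large $\Lambda$,
\begin{equation}\label{eq:Pv}
\Pu\big(D^2v(x)-D^2v(a)\big)\ge0\qquad\text{for all }x,a\in E_0\setminus\Sigma .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Take $q=5$, let $Q$ be the interior of $Q_{1/8}$, and define
\[
F_0(M)=\inf_{a\in E_0\setminus\Sigma}\Pu\big(M-D^2v(a)\big).
\]
By \eqref{eq:Pv}, $F_0(D^2v(x))=0$ for $x\in Q\setminus\Sigma$. Hence $F_0$ is finite, and it inherits \eqref{Al} from $\Pu$. By Lemma~\ref{lem:notouch}, at a point of $\Sigma$ the function $v$ is not twice differentiable, and no $C^2$ function touches it from above or from below. So $v$ is a viscosity solution in $Q$.

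The set $\Sigma\cap Q\subset Q_{1/9}$ is compact, and it is null because $3\theta<1$. By \eqref{eq:frostman} with $k=-1$, the measure $m_1\otimes\dots\otimes m_d$ gives mass at most $Cr^{d(1-\nu_0)}$ to cubes of side $r$. Hence $\dim_H(\Sigma\cap Q)\ge d(1-\nu_0)$. For $k\ge2$, Lemma~\ref{lem:measure} shows that $\Omega_k\cap Q_{1/9}$ has measure at least $cL^{-d\nu_0k}$. With Lemma~\ref{lem:size} we get
\[
\int_{Q_{1/9}}\|D^2v\|^\varepsilon\,dx\ge c\sum_{k\ge2}L^{(\varepsilon\mu-d\nu_0)k}.
\]
By \eqref{eq:limits} we can choose $N$ so large that $d\nu_0<\varepsilon\mu<\varepsilon$. This completes the proof.
\end{proof}

\section{Failure of comparison}\label{sec:comparison}

We deduce Theorem~\ref{thm:main} from the following result.

\begin{theorem}\label{thm:comparison}
Let $q$, $d$ and $\gamma$ be as in Theorem~\ref{thm:main}. There are a Hamiltonian $F$ of the form \eqref{H} and continuous functions $u$ and $v$, all $\Z^d$-periodic in $x$, such that
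\[
F(D^2u,x)\ge1\qquad\text{and}\qquad F(D^2v,x)\le-1\qquad\text{in }\R^d
\]
in the viscosity sense.
\end{theorem}

For smooth $u$ and $v$ this would be impossible, as one sees at a maximum point of $u-v$.

We keep the notation of Section~\ref{sec:singular} and put $\nu=2\nu_0$. The bound in \eqref{eq:range} equals $\bar\mu/(1+\bar\mu)$ for $\bar\mu=(q-4)/(q-2)$. By \eqref{eq:limits} we can therefore fix $N$ so large that
\begin{equation}\label{eq:exponents}
0<\nu<\mu<1\qquad\text{and}\qquad\gamma\,(1+\mu-\nu)<\mu-\nu .
\end{equation}
We first build a periodic function $w$, less singular than $v$, that is strictly convex in some direction at every point outside $\Sigma$. We begin in one dimension.

\begin{lemma}\label{lem:psi}
For each $i$ there is a $1$-periodic function $\psi_i\in C^{1,1-\nu}(\R)$ such that, outside $\Sigma_i+\Z$, the derivative $\psi_i'$ is locally Lipschitz and
\[
\psi_i''\ge c\,\dist(\cdot,\Sigma_i+\Z)^{-\nu}\qquad\text{almost everywhere.}
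\]
\end{lemma}

\begin{proof}
For $t\in[-\frac12,\frac12]$ and $k\ge-1$ put
\[
g_k(t)=\big|E_{k,i}\cap[-\tfrac12,t]\big|-|E_{k,i}|\;m_i\big([-\tfrac12,t]\big),\qquad g=\sum_{k\ge-1}L^{\nu k}g_k .
\]
The measures $\mathbf 1_{E_{k,i}}dt$ and $|E_{k,i}|\,m_i$ give the same mass to each interval of $E_{k,i}$. Hence $g_k$ vanishes at $\pm\frac12$ and outside $E_{k,i}$, and $|g_k|\le CL^{-k}$. By \eqref{eq:frostman}, the oscillation of $g$ on an interval of length $L^{-l}$ is at most
\[
C\sum_{k\le l}L^{\nu k}L^{-l+\nu_0(l-k)}+C\sum_{k>l}L^{(\nu-1)k}\ \le\ CL^{-(1-\nu)l},
\]
where we used $\nu_0<\nu<1$. So $g$ extends to a periodic function of class $C^{0,1-\nu}$.

Outside $\Sigma_i$ the sum is locally finite, and $g'=\sum_kL^{\nu k}\mathbf 1_{E_{k,i}}$ almost everywhere. If $t\in E_{k,i}\setminus E_{k+1,i}$, then \eqref{eq:nested} gives $\dist(t,\Sigma_i+\Z)\ge cL^{-k}$, while $g'(t)\ge L^{\nu k}$. Let $\psi_i$ be a primitive of $g-\int_0^1g$.
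\end{proof}

\begin{lemma}\label{lem:w}
There is a continuous $\Z^d$-periodic function $w$, smooth outside $\Sigma$, such that
\[
\lmax(D^2w)\ge c\rho^{-\nu}\quad\text{and}\quad\|D^2w\|\le C\rho^{-\nu}\qquad\text{outside }\Sigma,
\]
and $|\mathsf D_\zeta w(x)|\le C|\zeta|^{2-\nu}$ for all $x\in\Sigma$ and $\zeta\in\R^d$.
\end{lemma}

\begin{proof}
Let $\omega$ be a smooth even probability density supported in $[-1,1]$. For $\tau\ge0$ put $\Psi_i(t,\tau)=\int\psi_i(t-\tau\xi)\,\omega(\xi)\,d\xi$. Since $\psi_i\in C^{1,1-\nu}$ and $\omega$ is even, the usual estimates for mollifiers give, for $\tau>0$,
\begin{equation}\label{eq:moll}
|\Psi_i-\psi_i|\le C\tau^{2-\nu},\qquad|\partial_\tau\Psi_i|\le C\tau^{1-\nu},\qquad\|D^2_{(t,\tau)}\Psi_i\|\le C\tau^{-\nu}.
\end{equation}
Let $\tilde\rho$ be the regularized distance to $\Sigma$ of \cite[Chapter~VI, Theorem~2]{St}. It is smooth outside $\Sigma$, with
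\[
\tilde\rho\asymp\rho,\qquad|D\tilde\rho|\le C,\qquad\|D^2\tilde\rho\|\le C/\rho .
\]
It is periodic, being built from the dyadic Whitney cubes of a periodic set. For a small $\varepsilon>0$ define
\[
w(x)=\sum_{i=1}^d\Psi_i\big(x_i,\varepsilon\tilde\rho(x)\big).
\]
By the chain rule and \eqref{eq:moll}, outside $\Sigma$ the matrix $D^2w$ differs from the diagonal matrix with entries $\partial_{tt}\Psi_i(x_i,\varepsilon\tilde\rho)$ by at most $C\varepsilon^{1-\nu}\rho^{-\nu}$, with $C$ independent of $\varepsilon$.

Let $x\notin\Sigma$. As $\Sigma$ is a product set, there is $j$ with $\dist(x_j,\Sigma_j+\Z)=\rho(x)$. If $\varepsilon$ is small, then $\varepsilon\tilde\rho\le\rho/2$, and Lemma~\ref{lem:psi} gives $\partial_{tt}\Psi_j(x_j,\varepsilon\tilde\rho(x))\ge c\rho(x)^{-\nu}$ with $c$ independent of $\varepsilon$. Fixing $\varepsilon$ small enough, we obtain both bounds on $D^2w$.

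Finally, $w$ differs from the $C^{1,1-\nu}$ function $\sum_i\psi_i(x_i)$ by at most $C\rho^{2-\nu}$. For $x\in\Sigma$ we have $\rho(x\pm\zeta)\le|\zeta|$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $v$ be the function of Section~\ref{sec:singular}, and let $u=v+w$. We work on the torus $\R^d/\Z^d$ and write $|x-a|\le1/2$ for its distance.

\step{1}{The Hamiltonian.} By \eqref{eq:pucci} and Lemma~\ref{lem:w} we can fix $\Lambda$ so large that \eqref{eq:Pv} holds and
\begin{equation}\label{eq:Pw}
\Pu(D^2w)\ge3\rho^{-\nu}\qquad\text{outside }\Sigma .
\end{equation}
The Hessian of $v$ is bounded outside $E_0$. Replacing any point outside $E_0$ by a fixed point of $E_0\setminus\Sigma$, we deduce from \eqref{eq:Pv} that
\begin{equation}\label{eq:Pv2}
\Pu\big(D^2v(x)-D^2v(a)\big)\ge-C\qquad\text{for all }x,a\notin\Sigma .
\end{equation}
Let $\|M\|_1$ be the sum of the absolute values of the eigenvalues of $M$. For a constant $K>0$ to be chosen, define
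\begin{equation}\label{eq:F}
F(M,x)=\inf_{a\notin\Sigma}\Big\{\Pu\big(M-D^2v(a)\big)+|x-a|^\gamma\big(\tfrac12\|M\|_1+K\big)\Big\}-1 .
\end{equation}
This is finite, by \eqref{eq:Pv2} and the Lipschitz continuity of $\Pu$. It is of the form \eqref{H}. Indeed, let $\mathbb A$ be the complement of $\Sigma$, and let $\mathbb B$ consist of the pairs $\beta=(B,B')\in\Sym^2$ with $I\le B\le\Lambda I$ and $\|B'\|\le1/2$. Then take
\[
\sigma=\sqrt{2\big(B+|x-a|^\gamma B'\big)},\qquad f=K|x-a|^\gamma-1,\qquad\pi=\Tr\big(BD^2v(a)\big).
\]
We have $I\le\sigma\sigma^\top\le(2\Lambda+1)I$, and the matrix square root is Lipschitz on this range.

\step{2}{The inequalities outside $\Sigma$.} Let $x\notin\Sigma$ and write $\rho=\rho(x)$. The choice $a=x$ in \eqref{eq:F} gives $F(D^2v(x),x)\le-1$. To obtain $F(D^2u(x),x)\ge1$ we must show that, for every $a\notin\Sigma$,
\[
G:=\Pu\big(D^2w(x)+D^2v(x)-D^2v(a)\big)+|x-a|^\gamma\big(\tfrac12\|D^2u(x)\|_1+K\big)\ \ge\ 2 .
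\]
Let $\eta\in(0,1/2)$. Suppose first that $|x-a|\le\eta\rho^{1+\mu-\nu}$. Then the segment from $x$ to $a$ stays at distance at least $\rho/2$ from $\Sigma$. By Lemma~\ref{lem:size},
\[
\|D^2v(x)-D^2v(a)\|\le C\rho^{-1-\mu}|x-a|\le C\eta\rho^{-\nu}.
\]
By \eqref{eq:Pw} we can fix $\eta$, independently of $K$, so that $G\ge2\rho^{-\nu}\ge2$ in this case.

Suppose now that $|x-a|>\eta\rho^{1+\mu-\nu}$. By \eqref{eq:Pv2} and Lemma~\ref{lem:w}, the first term of $G$ is at least $-C\rho^{-\nu}$. Since $\nu<\mu$ and $\rho$ is bounded below outside $E_0$, Lemmas~\ref{lem:size} and~\ref{lem:w} give $\frac12\|D^2u(x)\|_1\ge c\rho^{-\mu}-C_1$ for some constant $C_1$. For $K\ge C_1$ we get
\[
G\ \ge\ -C\rho^{-\nu}+\eta^\gamma\rho^{\gamma(1+\mu-\nu)}\big(c\rho^{-\mu}+K-C_1\big).
\]
By \eqref{eq:exponents} we have $\mu-\gamma(1+\mu-\nu)>\nu$. Hence there is $\rho_0>0$, independent of $K\ge C_1$, such that $G\ge2$ whenever $\rho\le\rho_0$. For $\rho>\rho_0$ the inequality $G\ge2$ holds once $K$ is large enough.

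As $u$ and $v$ are smooth outside $\Sigma$ and $F$ is monotone in $M$, the viscosity inequalities hold at all points outside $\Sigma$.

\step{3}{The points of $\Sigma$.} Let $x\in\Sigma$. If a $C^2$ function touched $u$ from above at $x$, we would have $\mathsf D_\zeta u(x)\le C|\zeta|^2$ for small $\zeta$. But for $\zeta=\zeta_k^+$, Lemmas~\ref{lem:notouch} and~\ref{lem:w} give
\[
\mathsf D_\zeta u(x)\ge c|\zeta|^{2-\mu}-C|\zeta|^{2-\nu},
\]
which is a contradiction for large $k$. In the same way, using $\zeta_k^-$, no $C^2$ function touches $v$ from below at $x$. So there is nothing to check on $\Sigma$.
\end{proof}

It remains to turn the failure of comparison into two solutions. For this we follow \cite{CKLS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Subsolutions and supersolutions in the wrong order.} Take $F$, $u$ and $v$ from Theorem~\ref{thm:comparison}. Replace them by $F(M,x/\varepsilon)$, $\varepsilon^2u(x/\varepsilon)$ and $\varepsilon^2v(x/\varepsilon)$. This preserves the form \eqref{H}, the constant $\lambda$ and the two inequalities. For small $\varepsilon$, the number $S:=\max(\sup|u|,\sup|v|)$ then satisfies
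\[
2S<\min(T,\tau),\qquad\text{where }\tau:=\lambda/(2d).
\]
Let $b(x)=1-\sum_ix_i^2$. By \eqref{Al}, the functions
\[
U_{\rm sub}=u-S+\tau b,\qquad U_{\rm sup}=v+S-\tau b
\]
are a subsolution and a supersolution of the equation in \eqref{D}. They satisfy $U_{\rm sub}\le0\le U_{\rm sup}$ on $\partial B_1$, and yet $U_{\rm sub}(0)>0>U_{\rm sup}(0)$. Likewise,
\[
V_{\rm sub}=u-S+(T-t),\qquad V_{\rm sup}=v+S-(T-t)
\]
are a subsolution and a supersolution of the equation in \eqref{P}, for all $t<T$. They satisfy $V_{\rm sub}\le0\le V_{\rm sup}$ at $t=T$, and $V_{\rm sub}>0>V_{\rm sup}$ at $t=0$.

\step{2}{Solutions.} For $j\ge1$ put
\[
F_j(M,x)=\sup_y\big\{F(M,y)-j|x-y|\big\}.
\]
These Hamiltonians are periodic and satisfy \eqref{Al} with the same $\lambda$. They decrease to $F$ locally uniformly, and $|F_j(0,x)|\le C$ with $C$ independent of $j$. Moreover $|F_j(M,x)-F_j(M,y)|\le j|x-y|$ for all $M$. So the standard comparison principle holds for $F_j$, both in $B_1$ and for the parabolic equation on the torus \cite[Sections 3, 5.C and 8]{CIL}.

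Perron's method, with the barriers $\pm Cb$ and $\pm C(T-t)$, now yields a solution $U_j$ of \eqref{D} and a periodic solution $V_j$ of \eqref{P} for the Hamiltonian $F_j$. We construct $V_j$ on the time interval $(-1,T]$. Since $F_j\ge F$, the functions $U_{\rm sub}$ and $V_{\rm sub}$ are subsolutions for $F_j$. Hence $U_j\ge U_{\rm sub}$ and $V_j\ge V_{\rm sub}$.

By the Krylov--Safonov theorem for viscosity solutions \cite{CC,Wa}, the functions $U_j$ and $V_j$ satisfy interior H\"older estimates that depend only on $d$, $\lambda$, their supremum norms and $\sup|F_j(0,\cdot)|$. Together with the barriers, this makes them equicontinuous on $\overline B_1$ and on $[0,T]\times\R^d$, respectively. A subsequence converges uniformly. By stability, the limits are viscosity solutions $U^+\ge U_{\rm sub}$ of \eqref{D} and $V^+\ge V_{\rm sub}$ of \eqref{P}.

The same argument with $\inf_y\{F(M,y)+j|x-y|\}$ gives solutions $U^-\le U_{\rm sup}$ and $V^-\le V_{\rm sup}$. By Step~1, $U^+(0)>0>U^-(0)$ and $V^+(0,\cdot)>0>V^-(0,\cdot)$.
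\end{proof}

\begin{remark}\label{rem:smooth}
Because the inequalities in Theorem~\ref{thm:comparison} are strict, $F$ can be made smooth. First mollify it in $M$ at a small fixed scale. This preserves \eqref{Al} and \eqref{Ag} and changes $F$ uniformly little. Then let $\tilde F(M,x,s)$ be the mollification of the result in $x$ at scale $s$. With $\langle M\rangle=(1+\Tr M^2)^{1/2}$, condition \eqref{Ag} gives
\[
|\tilde F(M,x,s)-\tilde F(M,x,0)|+s\,|\partial_s\tilde F(M,x,s)|\le Cs^\gamma\langle M\rangle .
\]
Take $s=s(M)=\varepsilon\langle M\rangle^{-1/\gamma}$, so that $\|Ds(M)\|\le Cs/\langle M\rangle$. The function $\tilde F(M,x,s(M))$ is of class $C^\infty$, satisfies \eqref{Ag}, and lies within $C\varepsilon^\gamma$ of $\tilde F(M,x,0)$. The dependence of $s$ on $M$ changes its $M$-derivative by at most $C\varepsilon^\gamma$, so \eqref{Al} holds with $\lambda/2$ when $\varepsilon$ is small. Twice this Hamiltonian satisfies the inequalities of Theorem~\ref{thm:comparison}, and the proof above shows that \eqref{P} and \eqref{D} again have two solutions after rescaling.
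\end{remark}

\begin{thebibliography}{99}

\bibitem{ASS} S.~N. Armstrong, L.~E. Silvestre and C.~K. Smart. Partial regularity of solutions of fully nonlinear, uniformly elliptic equations. \emph{Comm. Pure Appl. Math.}, 65:1169--1184, 2012.

\bibitem{BRT} J.~Backhoff-Veraguas, A.~M. Reppen and L.~Tangpi. Stochastic control of optimized certainty equivalents. \emph{SIAM J. Financial Math.}, 13, 2022. arXiv:2001.10108.

\bibitem{BS} G.~Barles and P.~E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.}, 4:271--283, 1991.

\bibitem{Br} K.~K. Brustad. Counterexamples to the comparison principle in the special Lagrangian potential equation. \emph{Calc. Var. Partial Differential Equations}, 63, 2024.

\bibitem{Ca} L.~A. Caffarelli. Interior a priori estimates for solutions of fully non-linear equations. \emph{Ann. of Math.}, 130:189--213, 1989.

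\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e. \emph{Fully Nonlinear Elliptic Equations}. American Mathematical Society, 1995.

\bibitem{CCKS} L.~Caffarelli, M.~G. Crandall, M.~Kocan and A.~\'Swi\k{e}ch. On viscosity solutions of fully nonlinear equations with measurable ingredients. \emph{Comm. Pure Appl. Math.}, 49:365--397, 1996.

\bibitem{Chu} B.~Chu. On singular sets of fully nonlinear uniformly elliptic equations. arXiv:2608.18217, 2026.

\bibitem{CIL} M.~G. Crandall, H.~Ishii and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem{CKLS} M.~G. Crandall, M.~Kocan, P.-L. Lions and A.~\'Swi\k{e}ch. Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations. \emph{Electron. J. Differential Equations}, No.~24, 1999.

\bibitem{FS} W.~H. Fleming and P.~E. Souganidis. On the existence of value functions of two-player, zero-sum stochastic differential games. \emph{Indiana Univ. Math. J.}, 38:293--314, 1989.

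\bibitem{GH} C.~E. Guti\'errez and Q.~Huang. Partial $C^{2,\alpha}$ and $W^{2,VMO}$ regularity for nondifferentiable fully nonlinear elliptic equations and Isaacs equations. arXiv:2611.00137, 2026.

\bibitem{IL} H.~Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations}, 83:26--78, 1990.

\bibitem{JS} R.~Jensen and A.~\'Swi\k{e}ch. Uniqueness and existence of maximal and minimal solutions of fully nonlinear elliptic PDE. \emph{Commun. Pure Appl. Anal.}, 4:199--207, 2005.

\bibitem{Kr} N.~V. Krylov. To the theory of viscosity solutions for uniformly elliptic Isaacs equations. \emph{J. Funct. Anal.}, 267:4321--4340, 2014.

\bibitem{Na} N.~Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 24:537--549, 1997.

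\bibitem{NTV} N.~Nadirashvili, V.~Tkachev and S.~Vl\u{a}du\c{t}. A non-classical solution to a Hessian equation from Cartan isoparametric cubic. \emph{Adv. Math.}, 231:1589--1597, 2012.

\bibitem{NV1} N.~Nadirashvili and S.~Vl\u{a}du\c{t}. Nonclassical solutions of fully nonlinear elliptic equations. \emph{Geom. Funct. Anal.}, 17:1283--1296, 2007.

\bibitem{NV2} N.~Nadirashvili and S.~Vl\u{a}du\c{t}. Singular viscosity solutions to fully nonlinear elliptic equations. \emph{J. Math. Pures Appl.}, 89:107--113, 2008.

\bibitem{Sa} M.~V. Safonov. Nonuniqueness for second-order elliptic equations with measurable coefficients. \emph{SIAM J. Math. Anal.}, 30:879--895, 1999.

\bibitem{St} E.~M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. Diffusion processes with continuous coefficients, I. \emph{Comm. Pure Appl. Math.}, 22:345--400, 1969.

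\bibitem{Wa} L.~Wang. On the regularity theory of fully nonlinear parabolic equations: I. \emph{Comm. Pure Appl. Math.}, 45:27--76, 1992.

\end{thebibliography}

\end{document}
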